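\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\meas}{meas}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Contraction semigroups that are not limits of\\ implicit Euler schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The converse of the Crandall--Liggett theorem is shown to be false.
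A strongly continuous contraction semigroup on a closed convex subset of a Banach space is
constructed that has no Lipschitz continuous orbit, and hence no dissipative generator.
In spaces with uniform normal structure, which include all uniformly convex spaces, Lipschitz
orbits are shown to be dense. This extends K\=omura's theorem without any smoothness
assumption on the norm.
\end{abstract}

{\bf AMS subject classifications.} 47H20, 47H06, 34G25, 65J08

\section{Introduction}

Let $X$ be a real Banach space, and let $F$ be a dissipative set-valued mapping in $X$.
Under a range condition, the implicit Euler scheme for the differential inclusion
\begin{equation}
\label{DI}
\dot x(t)\in F(x(t)),\quad t\ge0,
\end{equation}
converges, and its limits form a semigroup of nonexpansive mappings. This is the theorem of
Crandall and Liggett \cite{CLa}, the nonlinear counterpart of one half of the Hille--Yosida
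theorem. The other half is the generation problem: does every strongly continuous contraction
semigroup on a closed convex set come from an inclusion \eqref{DI}? Since orbits starting in
the domain of $F$ are Lipschitz continuous, a more modest question is whether such a semigroup
has at least one Lipschitz orbit. A survey of the theory is given in \cite{Crandall}.

\medskip

In Hilbert spaces, K\=omura \cite{Komura} proved that the infinitesimal generator is densely
defined, and both questions have a positive answer (see also \cite{CP,Kato}). Baillon
\cite{Baillon} extended this to uniformly smooth spaces, and Reich \cite{Reich80,Reich81} to
reflexive spaces with a uniformly G\^ateaux differentiable norm. These proofs show that certain
approximate resolvents converge, which can fail for a nonsmooth norm in dimension three
\cite{CLb}. It is also known that the infinitesimal generator need not be densely defined
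\cite{Webb,CLa} and that different mappings $F$ can generate the same semigroup \cite{CLa}.
None of these phenomena excludes the existence of $F$. To the best of the author's knowledge,
both questions have remained open in general Banach spaces, and even in uniformly convex ones.

The present paper answers both questions in the negative. Theorem \ref{main} provides a
semigroup in which no orbit is even H\"older continuous. Theorem \ref{positive} shows that
this is impossible in spaces with uniform normal structure, where every semigroup has a generator
in the sense of mild solutions. Proposition \ref{whole} shows that a generator can also fail
to exist when the semigroup acts on a whole Banach space.

\medskip

The method bears a resemblance to Rieger's semi-implicit Euler schemes \cite{Rieger}. There, the
dissipative part of an inclusion is advanced by solving an equation, and the set-valued part
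is added explicitly. The reachable states are then parameterized by the explicit choices, and
distances between trajectories are bounded by accumulated defects.

In Section \ref{sec:free}, a point of
the convex set is a record of the choices made in a split scheme, and the distance is defined
as the least accumulated defect. Stability then holds by definition. The main work is a
martingale argument showing that the distance does not collapse. In Section \ref{sec:averaged},
the unknown implicit inclusion is replaced by an implicit equation with a sharp defect estimate.

\section{Preliminaries}

Let $C\subset X$ be nonempty, closed and convex. A \emph{contraction semigroup} on $C$ is a
family of nonexpansive mappings $S(t):C\to C$, $t\ge0$, such that $S(0)$ is the identity,
$S(t+s)=S(t)S(s)$, and every orbit $t\mapsto S(t)x$ is continuous.

A set-valued mapping $F$ with domain $D(F)=\{x: F(x)\neq\emptyset\}$ is \emph{dissipative}
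(equivalently, $-F$ is accretive) if
\[\|x-x'\|\le\|x-x'-h(y-y')\|\quad\text{for all}\ h>0,\ y\in F(x),\ y'\in F(x').\]

\begin{definition}
\label{def:generate}
A continuous function $u:[0,\infty)\to X$ is a mild solution of \eqref{DI} if for all
$T,\epsilon>0$ there are times $0=t_0<\ldots<t_N$ with $t_N\ge T$ and
$h_n:=t_n-t_{n-1}\le\epsilon$, and vectors $x_n,g_n$, such that
\[x_n\in x_{n-1}+h_nF(x_n)+h_ng_n,\quad \sum_{n=1}^Nh_n\|g_n\|\le\epsilon,\quad
\max_{0\le n\le N}\|x_n-u(t_n)\|\le\epsilon.\]
A dissipative mapping $F$ generates $S$ if $\overline{D(F)}=C$ and every orbit of $S$ is a
mild solution of \eqref{DI}.
\end{definition}

No range condition is required here. Generation by the exponential formula of \cite{CLa} is a
special case, so the negative results below apply to that notion as well.

\begin{lemma}
\label{lem:Lip}
If $F$ generates $S$, then the orbit of every $x\in D(F)$ is Lipschitz continuous.
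\end{lemma}

\begin{proof}
For $y\in F(x)$, Theorem \ref{benilan} gives
$\|S(s+t)x-S(s)x\|\le\|S(t)x-x\|\le t\|y\|$.
\end{proof}

Lebesgue measure is denoted by $\meas$. The norm and the inner product of $L^2(\R)$ are
denoted by $|\cdot|$ and $\langle\cdot,\cdot\rangle$.

\section{The freely parameterized split scheme}
\label{sec:free}

The mapping
\begin{equation}
\label{split}
x\mapsto S(t)x+a(z-S(t)x),\qquad t\ge0,\ a\in[0,1],\ z\in C,
\end{equation}
is a split step similar to that of \cite[Section 4]{Rieger}. It combines a nonexpansive step for
the dissipative part with an explicit step for the set-valued field $C-x$. The set $C$ in the
following theorem will be built from formal repetitions of \eqref{split}.

\begin{theorem}
\label{main}
For every sequence $(\delta_j)_{j\ge1}$ of positive numbers, there exist a Banach space $X$,
a nonempty bounded closed convex set $C\subset X$ and a contraction semigroup $S$ on $C$ such that
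\begin{equation}
\label{sojourn}
\meas\{t\ge0:\|S(t)x-y\|<\tfrac1{4j}\}\le\delta_j\quad\text{for all}\ x,y\in C,\ j\ge1.
\end{equation}
\end{theorem}

\begin{corollary}
For $\delta_j=2^{-j}$, no orbit of $S$ is H\"older continuous on any nontrivial interval,
and $S$ is not generated by any dissipative mapping.
\end{corollary}

\begin{proof}
By \eqref{sojourn}, for every $x\in C$ and $j\ge1$ there is some $t\le2^{1-j}$ with
$\|S(t)x-x\|\ge\frac1{4j}$. This applies to every point of every orbit. The second statement
follows from Lemma \ref{lem:Lip}.
\end{proof}

The semigroup is constructed in Section \ref{sec:space}. Section \ref{sec:chains} provides two
tools for estimating its distances from below, and \eqref{sojourn} is proved in Section
\ref{sec:sojourn}.

\subsection{Construction of the state space}
\label{sec:space}

Let $\gamma_1>\gamma_2>\ldots$ be positive numbers tending to zero. They will be specified in
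Section \ref{sec:sojourn}. A number $r>0$ has \emph{class} $1$ if $r>\gamma_2$, and class
$i\ge2$ if $\gamma_{i+1}<r\le\gamma_i$. Define
\[\psi(r):=1/i\ \text{ if $r$ has class $i$},\qquad \psi(0):=0,\]
so that $\psi\le1$ and $\psi(r)\to0$ as $r\to0$.

\begin{definition}
A tree $x=(\Omega,p,(\F_s)_{s\in\R},\tau)$ consists of a finite set $\Omega$, a strictly
positive probability $p$ on $\Omega$, a label $\tau:\Omega\to\R$, and a right-continuous
filtration that is trivial for $s<0$ and equals $2^\Omega$ for large $s$.
Isomorphic trees are identified. The finitely many $s$ with $\F_s\neq\F_{s-}$ are the jump
times of $x$.
\end{definition}

For $t\ge0$, set
\[S(t)x:=(\Omega,p,(\F_{s-t})_{s\in\R},\tau+t).\]
For finitely many trees $x_k$ and convex weights $a_k$, the \emph{mixture} $\sum_ka_kx_k$ is
the disjoint union of the $x_k$ with $a_k>0$. It carries the probabilities $a_kp_k$ and the given
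labels, and its atoms at a time $s\ge0$ are those of the components. A tree thus records which
convex combinations were formed, and how long ago.

\begin{definition}
\label{def:link}
Let $x=(\Omega,p,(\F_s),\tau)$ and $y=(\Omega',q,(\G_s),\tau')$ be trees. There are two kinds
of links between $x$ and $y$.
\begin{itemize}
\item[L1)] A bicausal link is a coupling $\pi$ of $p$ and $q$ such that for every $s$ and
all atoms $B$ of $\F_s$ and $B'$ of $\G_s$ with $\pi(B\times B')>0$,
\begin{equation}
\label{bicausal}
\pi(\,\cdot\,|B\times B')\ \text{has the marginals}\ p(\,\cdot\,|B)\ \text{and}\ q(\,\cdot\,|B').
\end{equation}
Its cost is $\E_\pi\psi(|\tau-\tau'|)$.
\item[L2)] A delay link requires $(\Omega,p,\tau)=(\Omega',q,\tau')$. It consists of a window
$I=[u,v)$ with $0\le u<v$ and a set $A=A_1\cup A_2$, where $A_1,A_2$ are disjoint and
$p(A_1)=p(A_2)>0$. For $s\notin I$, the fields $\F_s$ and $\G_s$ coincide. For all $s\in I$,
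one fixed tree has the atoms $A_1$ and $A_2$, the other has the atom $A$, and all remaining
atoms coincide. Its cost is $p(A)\psi(v-u)$, and its coupling is the diagonal one.
\end{itemize}
A chain is a finite sequence of trees with a link between any two consecutive ones. The distance
$d(x,y)$ is the infimum of the total costs of all chains from $x$ to $y$.
\end{definition}

Bicausal couplings underlie the nested or adapted Wasserstein distance \cite{PP,BBP}.
Delay links are added here to make the orbits continuous.

Diagonal and product couplings are bicausal, so $d$ is a pseudometric with $d\le1$.
Reordering or regrouping a mixture gives an isomorphic tree. Merging two equal components is a
bicausal link of cost zero, given by the graph of the folding map. Up to distance zero, mixtures
therefore obey the usual rules for convex combinations.

\begin{lemma}
\label{lem:rules}
For all trees $x,y,z$, all $t\ge0$ and all $a\in(0,1)$,
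\begin{align}
&d(S(t)x,S(t)y)\le d(x,y),\label{nonexp}\\
&d\big(S(t)(\tfrac12x+\tfrac12y),\tfrac12S(t)x+\tfrac12S(t)y\big)\le\psi(t),\label{mid}\\
&d\big(ax+(1-a)z,ay+(1-a)z\big)=a\,d(x,y).\label{cancel}
\end{align}
\end{lemma}

\begin{proof}
The mapping $S(t)$ turns every link into a link of the same cost, which gives \eqref{nonexp}.
For $t>0$, the two trees in \eqref{mid} are joined by a delay link with window $[0,t)$, where
$A$ is the whole sample space.

Mixing both ends of a link with $z$ gives a link whose cost is multiplied by $a$. In case L1),
the diagonal coupling is used on $z$. This proves ``$\le$'' in \eqref{cancel}.

For the converse, denote the left-hand side of \eqref{cancel} by $D$. Fix $\epsilon\in(0,1)$,
choose $n$ such that $\theta:=\frac{1-\epsilon}{na}\le\epsilon$, and set
\[z_k:=(1-\epsilon)\big((1-\tfrac kn)x+\tfrac kny\big)+\epsilon z,\qquad k=0,\ldots,n.\]
For $k<n$, there is a mixture $w_k$ of $x$, $y$ and $z$ such that, up to distance zero,
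\[z_k=\theta(ax+(1-a)z)+(1-\theta)w_k,\quad z_{k+1}=\theta(ay+(1-a)z)+(1-\theta)w_k.\]
The inequality already proved yields $d(z_k,z_{k+1})\le\theta D$, $d(x,z_0)\le\epsilon$ and
$d(z_n,y)\le\epsilon$. Hence $d(x,y)\le2\epsilon+n\theta D\le2\epsilon+D/a$.
\end{proof}

The embedding in the next proposition is an instance of a theorem of Capraro and Fritz \cite{CF}.
A proof is included for completeness.

\begin{proposition}
\label{prop:space}
There is a distance preserving map from the trees into a Banach space $X$ that turns mixtures
into convex combinations. The mappings $S(t)$ extend to a contraction semigroup on the closure
$C$ of its range.
\end{proposition}

\begin{proof}
Consider the vector space of finitely supported signed measures of total mass zero on the set
of trees. Each element can be written as $c(\mu-\nu)$ with $c>0$ and probability measures
$\mu,\nu$. Regard $\mu$ and $\nu$ as mixtures and set $\|c(\mu-\nu)\|:=c\,d(\mu,\nu)$.

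If $c(\mu-\nu)=c'(\mu'-\nu')$, then $c\mu+c'\nu'=c'\mu'+c\nu$, and \eqref{cancel} gives
\[c\,d(\mu,\nu)=(c+c')\,d\Big(\frac{c\mu+c'\nu'}{c+c'},\frac{c\nu+c'\nu'}{c+c'}\Big)=c'd(\mu',\nu').\]
Thus $\|\cdot\|$ is well-defined. It is absolutely homogeneous, and it is subadditive by
\eqref{cancel} and the triangle inequality. Let $X$ be the completion of the quotient by its
null space. If $[x]$ denotes the unit mass at $x$ and $o$ is a fixed tree, then
$x\mapsto[x]-[o]$ has the required properties. The set $C$ is convex with $\diam C\le1$, and
by \eqref{nonexp}, the $S(t)$ extend to a semigroup of nonexpansive mappings on $C$.

It remains to show that $C_0:=\{x\in C: S(t)x\to x\ \text{as}\ t\to0\}$ equals $C$. The set
$C_0$ is closed and invariant under $S$. Since \eqref{mid} extends to $C$, it is closed under
midpoints and hence convex. It contains the one-point trees, for which $d(S(t)x,x)\le\psi(t)$.
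Any other tree has the form $S(t)x'$, where $t$ is its first jump time and $x'$ is a mixture of
trees with fewer points. By induction, $C_0$ contains all trees.
\end{proof}

\subsection{Properties of chains}
\label{sec:chains}

Consider a chain of trees $x^k=(\Omega_k,p_k,(\F^k_s),\tau^k)$, $k=0,\ldots,m$, whose $k$-th
link has the coupling $\pi_k$. Its \emph{law} is the probability
\begin{equation}
\label{law}
\PP(\omega_0,\ldots,\omega_m):=p_0(\omega_0)\prod_{k=1}^m
\frac{\pi_k(\omega_{k-1},\omega_k)}{p_{k-1}(\omega_{k-1})}
\end{equation}
on $\Omega_0\times\ldots\times\Omega_m$. Under $\PP$, the pair $(\omega_{k-1},\omega_k)$ has
the distribution $\pi_k$.

If the $k$-th link is a delay link with set $A$, it is called \emph{active} when $\omega_k\in A$.
Its class is the class of the length of its window. A chain is \emph{admissible} if the total
cost of its delay links is at most one, which means that
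\[\E\sum_{\text{active}}\psi(\text{length of the window})\le1.\]
Let $n_i$ be the number of active links of class at most $i$. Every admissible chain satisfies
\begin{equation}
\label{count}
\E n_i\le i.
\end{equation}

The first lemma removes long windows at the price of a factor that does not depend on the chain.

\begin{lemma}
\label{lem:remove}
For every admissible chain and every $j\ge1$, there is an admissible chain through the same trees
that has no delay link of class at most $j$, and whose law $\PP'$ satisfies
\[\PP(E)\le j/b+2^b\,\PP'(E)\quad\text{for all events $E$ and all}\ b>0.\]
\end{lemma}

\begin{proof}
Consider a delay link with set $A=A_1\cup A_2$ and window $[u,v)$. Define a coupling $\pi'$
as follows. It is diagonal outside $A$. Within $A$, the two coordinates choose their halves
$A_1$ or $A_2$ independently. If they choose the same half, they are equal, and otherwise
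they are conditionally independent. Then $\pi'(\omega,\omega)$ equals $p(\omega)$ for
$\omega\notin A$ and $p(\omega)/2$ for $\omega\in A$.

This coupling is bicausal. For $s<u$, the set $A$ lies in one common atom, so both coordinates
are always in the same atom. For $u\le s<v$, conditioning one coordinate on $A_1$ or $A_2$
leaves the other with the distribution $p(\,\cdot\,|A)$. For $s\ge v$, every atom lies in
$A_1$, in $A_2$ or outside $A$, and the conditional couplings are diagonal or product couplings.

Replace every delay link of class at most $j$ in this way. The new chain is admissible, and
\eqref{law} shows that $\PP(\omega)\le2^{n_j(\omega)}\PP'(\omega)$, where $n_j$ refers to the
original chain. Finally, $\PP(n_j>b)\le j/b$ by \eqref{count}.
\end{proof}

The second lemma shows that the two ends of a chain become correlated only within active windows.
Let $W$ be the union of all active windows. For a component $J=[u,v)$ of $W$ and a process $M$,
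write $\Delta_JM:=M_v-M_{u-}$.

\begin{lemma}
\label{lem:cov}
Assume that $x^0$ and $x^m$ have no common jump time. Let $f:\Omega_0\to L^2(\R)$ and
$f':\Omega_m\to L^2(\R)$ satisfy $|f|,|f'|\le1$, and set $M_s:=\E[f|\F^0_s]$ and
$M'_s:=\E[f'|\F^m_s]$. Then $Z:=\sum_J|\Delta_JM|\,|\Delta_JM'|$ satisfies
\[\E\langle f,f'\rangle\le\langle\E f,\E f'\rangle+\E Z\quad\text{and}\quad\E Z^2\le10.\]
\end{lemma}

\begin{proof}
Let $\HH_s$ be generated by $\F^0_s,\ldots,\F^m_s$. Then $\{s\notin W\}\in\HH_s$. Let
$B=B_0\times\ldots\times B_m$ be an atom of $\HH_s$ of positive probability in this event.
For every $k$, property \eqref{bicausal} holds for $\pi_k$ and $B_{k-1}\times B_k$. For a delay
link, this is because $B_{k-1}=B_k$. By \eqref{law}, the conditional law $\PP(\,\cdot\,|B)$ is
again of the form \eqref{law}, built from these conditional couplings. Its marginals are
therefore $p_k(\,\cdot\,|B_k)$, so that
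\begin{equation}
\label{immersion}
\E[f|\HH_s]=M_s\quad\text{and}\quad\E[f'|\HH_s]=M'_s\quad\text{on}\ \{s\notin W\}.
\end{equation}

Consider the finite grid consisting of $-1$, the jump times of all trees of the chain and the
endpoints of all windows. Its first and last points are not in $W$. Let
$-1=\rho_0\le\rho_1\le\ldots$ enumerate the grid points outside $W$, where only the last one is
repeated. The $\rho_l$ are stopping times for $(\HH_s)$. By \eqref{immersion}, both
$(M_{\rho_l})_l$ and $(M'_{\rho_l})_l$ are martingales for $(\HH_{\rho_l})_l$. Hence
\[\E\langle f,f'\rangle=\langle\E f,\E f'\rangle
+\E\sum_{l\ge1}\langle M_{\rho_l}-M_{\rho_{l-1}},M'_{\rho_l}-M'_{\rho_{l-1}}\rangle.\]
If no grid point lies strictly between $\rho_{l-1}$ and $\rho_l$, then one of the two increments
vanishes, because there is no common jump time. The remaining indices $l$ correspond to the
components $J$ of $W$, with increments $\Delta_JM$ and $\Delta_JM'$. This proves the first
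estimate. The second follows from Lemma \ref{martingale}, since $Z$ is at most the mean of the
two quadratic variations.
\end{proof}

\subsection{Dynamic properties}
\label{sec:sojourn}

The parameters are now fixed. Set $\alpha_1:=\frac14$, and whenever $\alpha_i$ is defined, set
\[\beta_i:=\tfrac18\,\alpha_i\,2^{-2i/\alpha_i}.\]
For $i\ge2$, choose $\kappa_i>0$, then $r_i\in\N$, and then $\alpha_i\in(0,\alpha_{i-1}]$ such that
\begin{equation}
\label{choice}
4i\kappa_i+4\Big(\frac{2}{\kappa_i^2r_i}+(1+r_i^2)\alpha_i\Big)^{1/2}\le2^{-i}\beta_{i-1}.
\end{equation}
The sequence $(\beta_i)$ is decreasing. Put $N_1:=1$ and $N_i:=1+r_i(N_1+\ldots+N_{i-1})$, and
choose positive numbers $\ell_i$, strictly decreasing to zero, such that
\begin{equation}
\label{ell}
\sum_{i>j}2N_i^2\ell_i/\beta_i\le\delta_j\quad\text{for all}\ j\ge1.
\end{equation}
Finally, set $\gamma_i:=\alpha_i\ell_i/i$. Then
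\begin{equation}
\label{short}
r\le\alpha_i\ell_i\,\psi(r)\quad\text{whenever $r$ has class at least}\ i\ge2.
\end{equation}

For $r\in\R$, define the unit vector
$e_j(r):=(2\ell_j)^{-1/2}\mathbf 1_{[r,r+2\ell_j]}\in L^2(\R)$. Then
\begin{equation}
\label{kernel}
\langle e_j(r),e_j(r')\rangle=\max\Big\{0,1-\frac{|r-r'|}{2\ell_j}\Big\}.
\end{equation}

Every tree will be tested with a hierarchy of random variables. The first is the label. The
later ones record when information about the earlier ones is released.

\begin{definition}
\label{def:tests}
For a tree $x$, let $\T_1(x):=\{\tau\}$. Given $j<i$ and $T\in\T_j(x)$, set
$M_s:=\E[e_j(T)|\F_s]$, $T^{i,0}:=-1$ and
\[T^{i,k}:=\inf\{s>T^{i,k-1}:|M_s-M_{T^{i,k-1}}|\ge\kappa_i\},\quad k\ge1,\]
with $\inf\emptyset=\infty$. The family $\T_i(x)$ consists of $\tau$ and of
$T^{i,1},\ldots,T^{i,r_i}$ for all such $j$ and $T$, where infinite values are replaced by
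the value of $\tau$.
\end{definition}

The family $\T_i(x)$ has at most $N_i$ members. They take values in the finite set $V(x)$ of
all labels and jump times of $x$. Since translations are isometries of $L^2(\R)$, induction gives
$\T_i(S(t)x)=\{T+t:T\in\T_i(x)\}$.

Fix two trees $x,y$ and an index $j_0\ge1$. A time $t\ge0$ is called \emph{regular} if
$V(S(t)x)\cap V(y)=\emptyset$ and
\begin{equation}
\label{regular}
\langle\E e_i(T),\E e_i(T')\rangle\le\beta_i\quad
\text{for all}\ i>j_0,\ T\in\T_i(S(t)x),\ T'\in\T_i(y).
\end{equation}

\begin{lemma}
\label{lem:regular}
The set of times that are not regular has measure at most $\delta_{j_0}$.
\end{lemma}

\begin{proof}
The first condition excludes finitely many times. For $T\in\T_i(x)$ and $T'\in\T_i(y)$, identity
\eqref{kernel} shows that $t\mapsto\langle\E e_i(T+t),\E e_i(T')\rangle$ is nonnegative with
integral $2\ell_i$ over $\R$. Markov's inequality and \eqref{ell} complete the proof.
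\end{proof}

\begin{proposition}
\label{prop:agree}
Let $t$ be regular and $j>j_0$. Then every admissible chain from $S(t)x$ to $y$ satisfies
\begin{equation}
\label{agree}
\PP(|T-T'|\le\ell_j)\le\alpha_j\quad\text{for all}\ T\in\T_j(S(t)x),\ T'\in\T_j(y).
\end{equation}
\end{proposition}

\begin{proof}
The proof is by downward induction on $j$, for all admissible chains simultaneously. For all
large $j$, the number $\ell_j$ is smaller than the distance between the disjoint finite sets
$V(S(t)x)$ and $V(y)$, so that the event in \eqref{agree} is empty.

Let $j>j_0$, and assume the statement for all $i>j$. Consider first an admissible chain without
delay links of class at most $j$. Apply Lemma \ref{lem:cov} with $f=e_j(T)$ and $f'=e_j(T')$.
Define the class of a component $J$ of $W$ as the least class of the active windows that form it,
and let $Z_i$ be the contribution of the components of class $i$ to $Z$. Then $Z=\sum_{i>j}Z_i$.

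Fix $i>j$. There are at most $n_i$ components of class $i$. Each has length at most $L_i$, the
total length of all active windows of class at least $i$. By \eqref{short} and admissibility,
\begin{equation}
\label{length}
\PP(L_i>\ell_i)\le\alpha_i.
\end{equation}
Let $E_i$ be the event that some component $J$ of class $i$ satisfies both
$|\Delta_JM|\ge2\kappa_i$ and $|\Delta_JM'|\ge2\kappa_i$. All increments have norm at most $2$,
so $Z_i\le4\kappa_in_i$ outside $E_i$. By \eqref{count}, the bound $\E Z^2\le10$ and the
Cauchy--Schwarz inequality,
\begin{equation}
\label{Zi}
\E Z_i\le4i\kappa_i+4\,\PP(E_i)^{1/2}.
\end{equation}

Suppose that $E_i$ occurs with the component $J=[u,v)$. Then $[u,v]$ contains one of the
stopping times $T^{i,k}$, $k\ge1$. Otherwise $M_{u-}$ and $M_v$ would both be at distance less
than $\kappa_i$ from the value of $M$ at the last $T^{i,k}$, $k\ge0$, before $u$. In the same way,
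$[u,v]$ contains one of the times $(T')^{i,l}$.

By optional sampling and Lemma \ref{martingale}, the expected number of finite $T^{i,k}$,
$k\ge1$, is at most $\kappa_i^{-2}$, and the same holds for $T'$. Hence, outside an event of
probability at most $2/(\kappa_i^2r_i)$, the indices satisfy $k,l\le r_i$. If in addition
$L_i\le\ell_i$, then $|T^{i,k}-(T')^{i,l}|\le\ell_i$. For each of the $r_i^2$ pairs $(k,l)$, this
has probability at most $\alpha_i$ by the induction hypothesis. Together with \eqref{length},
\[\PP(E_i)\le\frac2{\kappa_i^2r_i}+(1+r_i^2)\alpha_i.\]

Now \eqref{choice} and \eqref{Zi} give $\E Z\le\sum_{i>j}2^{-i}\beta_{i-1}\le\beta_j$.
By \eqref{kernel}, Lemma \ref{lem:cov} and \eqref{regular},
\[\PP(|T-T'|\le\ell_j)\le2\,\E\langle e_j(T),e_j(T')\rangle\le4\beta_j.\]

For an arbitrary admissible chain, this estimate applies to the chain from Lemma
\ref{lem:remove}. With $b=2j/\alpha_j$, it follows that
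\[\PP(|T-T'|\le\ell_j)\le\tfrac12\alpha_j+2^{2j/\alpha_j}\cdot4\beta_j=\alpha_j.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $X$, $C$ and $S$ from Proposition \ref{prop:space}. Let $x,y$ be trees, let $t$ be regular
for $j_0=j$, and assume that $d(S(t)x,y)<\frac1{4j}$. Choose a chain from $S(t)x$ to $y$ of total
cost less than $\frac1{4j}$. It is admissible, and the label differences
$D_k:=|\tau^k(\omega_k)-\tau^{k-1}(\omega_{k-1})|$ satisfy
\[\E\sum_k\psi(D_k)<\frac1{4j}.\]
The probability that some $D_k$ has class at most $j$ is therefore less than $\frac14$.
By \eqref{short}, the sum of the remaining $D_k$ exceeds $\ell_{j+1}$ with probability at most
$\alpha_{j+1}\le\frac14$. Hence
\[\PP(|\tau^0-\tau^m|\le\ell_{j+1})>\tfrac12>\alpha_{j+1}.\]
This contradicts Proposition \ref{prop:agree}, because the labels belong to $\T_{j+1}$.
By Lemma \ref{lem:regular}, estimate \eqref{sojourn} holds for trees.

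Arbitrary $x,y\in C$ can be approximated by trees up to an error $\epsilon$. As $S(t)$ is
nonexpansive, the set $\{t:\|S(t)x-y\|<\frac1{4j}-2\epsilon\}$ has measure at most $\delta_j$.
Letting $\epsilon\to0$ gives \eqref{sojourn}.
\end{proof}

\begin{remark}
\begin{itemize}
\item[a)] Estimate \eqref{sojourn} passes to the smallest closed convex invariant set containing
a given point. This set is separable, so by the Banach--Mazur theorem one can take $X=C[0,1]$.
\item[b)] Each $S(t)$ has approximate fixed points, because $C$ is bounded and convex.
By \eqref{sojourn} and Fatou's lemma, however, no sequence $(x_n)$ satisfies
$\|S(t)x_n-x_n\|\to0$ for all $t\ge0$.
\end{itemize}
\end{remark}

\section{The averaged implicit Euler scheme}
\label{sec:averaged}

In this section, $S$ is an arbitrary contraction semigroup on a closed convex set $C\subset X$,
and $X$ has \emph{uniform normal structure}. This means that there is some $c_0<1$ such that
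every nonempty bounded convex set $B$ contains a point $z$ with
$\sup_{b\in B}\|b-z\|\le c_0\diam B$. Every uniformly convex space has this property, and every
space with this property is reflexive (see \cite{Bynum,Maluta}).

\begin{lemma}
\label{lem:bary}
There is some $c<1$ such that $\E\|\xi-\E\xi\|\le cD$ for every Bochner integrable random vector
$\xi$ with values in a subset of $X$ of diameter at most $D$.
\end{lemma}

\begin{proof}
Choose $n\ge2$ and $\epsilon>0$ with $(1-\frac1n)(1-n^2\epsilon)>c_0$, and set $c:=1-\epsilon$.
Assume that $D=1$ and $\E\|\xi-\E\xi\|>c$. Let $\xi_1,\ldots,\xi_n$ be independent copies of
$\xi$, and let $m_i$ be the mean of the $\xi_k$ with $k\neq i$. Then $\|\xi_i-m_i\|\le1$, and
$\E\|\xi_i-m_i\|>1-\epsilon$ by Jensen's inequality. Hence some realization satisfies
$\|\xi_i-m_i\|>1-n\epsilon$ for all $i$.

Let $x_i^*$ be a norming functional of $\xi_i-m_i$. The numbers $1-x_i^*(\xi_i-\xi_k)$,
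$k\neq i$, are nonnegative with mean less than $n\epsilon$, so each is less than $n^2\epsilon$.
In any convex combination $z=\sum_ka_k\xi_k$, some weight satisfies $a_i\le\frac1n$, and then
$\|\xi_i-z\|\ge(1-\frac1n)(1-n^2\epsilon)>c_0$. This contradicts uniform normal structure.
\end{proof}

For $x\in C$ and $\lambda,h>0$, one step of the averaged scheme is the solution $z$ of
\begin{equation}
\label{implicit}
z=x+\frac{2\lambda}{h}\,(w-z),\qquad w:=\frac1h\int_0^hS(r)z\,dr.
\end{equation}
Equivalently, $(h+2\lambda)z=hx+2\lambda w$, so there is a unique solution in $C$ by the
contraction principle. Equations of this form, with long averaging intervals, were used in
\cite{ST} to approximate common fixed points. Here $h$ is small, and no convergence as $h\to0$
will be needed.

\begin{definition}
A point $x\in C$ is $(L,\eta)$-slow if $\|S(s)x-x\|\le Ls+\eta$ for all $s\ge0$.
\end{definition}

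The following defect estimate is a variant of the classical bound for approximate resolvents
(see \cite{Kato,CLb}). It is essential that the coefficient of $\lambda L$ is one.

\begin{lemma}
\label{lem:defect}
If $x$ is $(L,\eta)$-slow, then for every $\sigma>0$,
\[\|z-x\|\le\lambda(L+\eta/\sigma)+2L(\sigma+h)+2\eta.\]
\end{lemma}

\begin{proof}
Set $a(s):=\|z-S(s)x\|$ and $\rho:=L(\sigma+h)+\eta$. For $s\in[h,h+\sigma]$, equation
\eqref{implicit} gives
\[(h+2\lambda)a(s)\le h\rho+\frac{2\lambda}h\int_0^ha(s-r)\,dr.\]
Since $a(s)\ge a(0)-\rho$, it follows that
\begin{equation}
\label{local}
h(a(0)-2\rho)\le\frac{2\lambda}h\int_0^h\big(a(s-r)-a(s)\big)\,dr.
\end{equation}
Moreover,
\[\int_h^{h+\sigma}\big(a(s-r)-a(s)\big)\,ds=\int_{h-r}^h\big(a(s)-a(s+\sigma)\big)\,ds
\le r(L\sigma+\eta).\]
Integrating \eqref{local} over $s$ therefore yields $\sigma(a(0)-2\rho)\le\lambda(L\sigma+\eta)$.
\end{proof}

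\begin{lemma}
\label{lem:slow}
The point $z$ is $(L',\frac{3hL'}{1-c})$-slow with $L':=\|z-x\|/\lambda$.
\end{lemma}

\begin{proof}
Set $\phi(s):=\|S(s)z-z\|$ and $D:=\max_{[0,h]}\phi$. By \eqref{implicit}, $\|z-w\|=hL'/2$, so that
\begin{equation}
\label{renewal}
\phi(s)\le\frac{hL'}2+\|S(s)z-w\|\le\frac{hL'}2+\frac1h\int_0^h\phi(|s-r|)\,dr.
\end{equation}
The set $\{S(r)z:0\le r\le h\}$ has diameter $D$. Write $w=\frac12(w_1+w_2)$, where $w_1$ and
$w_2$ are the means of the orbit over $[0,\frac h2]$ and $[\frac h2,h]$. The first inequality in
\eqref{renewal} and Lemma \ref{lem:bary}, applied on $[0,\frac h2]$, give
\[\bar\phi:=\frac2h\int_0^{h/2}\phi(s)\,ds\le\frac{hL'}2+\frac{cD}2+\frac D2.\]
For $s\in[0,h]$, one of the numbers $s$ and $h-s$ is at least $\frac h2$. Hence \eqref{renewal} implies
\[D\le\frac{hL'}2+\frac{\bar\phi}2+\frac D2\le\frac34hL'+\frac{3+c}4D,\]
that is, $D\le3hL'/(1-c)$.

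For $s\ge h$, the continuous function $g(s):=\phi(s)-L's$ satisfies
$g(s)\le\frac1h\int_0^hg(s-r)\,dr$ by \eqref{renewal}. Its smallest maximizer on any interval
$[0,T]$ must therefore lie in $[0,h]$, so that $g\le D$.
\end{proof}

\begin{theorem}
\label{positive}
Let $X$ have uniform normal structure, and let $S$ be a contraction semigroup on a closed convex
set $C\subset X$. Then the points with Lipschitz orbits are dense in $C$. The infinitesimal
generator $F_0(x):=\lim_{t\downarrow0}(S(t)x-x)/t$ is densely defined in $C$, and it generates $S$ in
the sense of Definition \ref{def:generate}.
\end{theorem}

\begin{proof}
Let $x_0\in C$ and $\epsilon>0$. Choose $\delta>0$ with $\|S(s)x_0-x_0\|\le\epsilon$ for
$s\le\delta$, and set
\[q_n:=2^{-n},\qquad L_0:=\epsilon/\delta,\qquad L_{n+1}:=(1+7q_n)L_n\le e^{14}L_0.\]
Points $x_n$ that are $(L_n,\delta q_n^3L_n)$-slow are constructed by induction. The point $x_0$
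has this property, because $s\mapsto\|S(s)x_0-x_0\|$ is subadditive.

Given $x_n$, let $x_{n+1}$ solve \eqref{implicit} with $x=x_n$, $\lambda=\delta q_n$ and
$h\le\sigma:=\delta q_n^2$. By Lemma \ref{lem:defect},
\[\|x_{n+1}-x_n\|\le\lambda L_n(1+q_n+4q_n+2q_n^2)\le\lambda L_{n+1}.\]
By Lemma \ref{lem:slow}, the point $x_{n+1}$ has the required property if $h$ is small enough.

The steps have total length at most $2e^{14}\epsilon$. The sequence thus converges to a point
within this distance of $x_0$, and the limit is $(e^{14}L_0,0)$-slow. This proves the first statement.

Since $X$ is reflexive, a Lipschitz orbit $u$ is differentiable almost everywhere, with
$\dot u=F_0(u)$. Hence $D(F_0)$ is dense in $C$, and $u$ is a mild solution by Theorem
\ref{benilan}. Every orbit is a uniform limit of Lipschitz orbits and is therefore a mild solution
as well. Finally, $F_0$ is dissipative as a pointwise limit of the dissipative mappings
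$x\mapsto(S(t)x-x)/t$.
\end{proof}

\section{An example on a whole space}

The semigroup of Theorem \ref{main} acts on a bounded set. A simpler obstruction to generation
occurs on a whole space, even when all orbits are Lipschitz. It builds on the observation of
Crandall and Liggett \cite{CLa} that a planar semigroup can have several generators in the
maximum norm.

Equip $\R^2$ with the maximum norm. For $n\in\N$, set
\[f_n(u,v):=\begin{cases}(-\theta,\theta),&n\ \text{even},\\(-\theta,\theta^3),&n\ \text{odd},\end{cases}
\qquad\theta:=\max\{-1,\min\{1,n(u-v)\}\}.\]
These fields are Lipschitz, and their Jacobians have nonnegative off-diagonal entries and zero row
sums. Their forward flows $\phi_n(t,\cdot)$ are therefore nonexpansive.

Let $\phi_\infty$ be the semiflow in which $u$ and $v$ approach each other, each at unit speed, and
stop when they meet. It agrees with $\phi_n$ until $|u-v|\le\frac1n$. From then on, both stay in
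the same square of side at most $\frac1n$. Hence $\phi_n\to\phi_\infty$ uniformly.

Let $K:=[-1,1]\times(\N\cup\{\infty\})$, where the second factor is the one-point compactification.
Then
\[(S(t)x)(k,n):=\phi_n(t,x(k,n))\]
defines a contraction semigroup on $X:=C(K,\R^2)$, and all its orbits are $1$-Lipschitz.

\begin{proposition}
\label{whole}
This semigroup is not generated by any dissipative mapping.
\end{proposition}

\begin{proof}
Assume that $F$ generates $S$, and let $y\in F(x)$. Fix $\zeta=(k,n)$ with $n<\infty$, and
choose a continuous $\chi:K\to[0,1]$ that equals one exactly at $\zeta$. Let $e$ be one of the
four signed coordinate vectors of $\R^2$, and let $\epsilon>0$. Then
\[\|S(t)(x+\epsilon\chi e)-x\|\ge\epsilon+t\,e\cdot f_n(x(\zeta)+\epsilon e)+o(t)
\quad\text{as}\ t\downarrow0.\]
The bracket from Theorem \ref{benilan} is upper semicontinuous and satisfies
$[\epsilon\chi e,y]=e\cdot y(\zeta)$. By that theorem, the left-hand side is at most
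$\epsilon+t\,e\cdot y(\zeta)+o(t)$. Letting $t\to0$ and then $\epsilon\to0$ for all four vectors
$e$ gives $y(\zeta)=f_n(x(\zeta))$.

Passing to the limit along even and along odd $n$ shows that
$y(k,\infty)=(-\theta,\theta)=(-\theta,\theta^3)$ for some $\theta=\theta(k)$. Hence
$\theta(k)\in\{-1,0,1\}$, and $\theta$ is constant because $y$ is continuous. If $x=(u,v)$
satisfied $u>v$ at $(1,\infty)$ and $u<v$ at $(-1,\infty)$, then $\theta(1)=1$ and
$\theta(-1)=-1$. Thus $D(F)$ misses a nonempty open set, which contradicts $\overline{D(F)}=X$.
\end{proof}

\section{Conclusion}

In general Banach spaces, dissipative inclusions and their Euler schemes do not account for all
contraction semigroups on convex sets. There are two separate obstructions. A semigroup may have no
Lipschitz orbit at all, and a semigroup whose orbits are all Lipschitz may still have no generator.
Uniform normal structure removes both.

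Three questions are not decided here. The first is whether Theorem \ref{positive} holds in every
reflexive space. The second is whether its generator always has an extension that satisfies the
range condition of \cite{CLa}. The third is whether a semigroup without Lipschitz orbits can act on
a whole Banach space.

\appendix

\section{Mild solutions and martingales}

The facts in the following theorem are standard (see \cite{Benilan,Crandall} and
\cite[Chapter 4]{Barbu}). The bracket
\[[a,b]:=\inf_{\lambda>0}\frac{\|a+\lambda b\|-\|a\|}{\lambda}\]
is upper semicontinuous and satisfies $[a,b]\le\|b\|$.

\begin{theorem}
\label{benilan}
Let $F$ be dissipative. Every mild solution $u$ of \eqref{DI} satisfies
\[\|u(t)-x\|\le\|u(0)-x\|+\int_0^t[u(s)-x,y]\,ds\]
for all $t\ge0$, $x\in D(F)$ and $y\in F(x)$. Every Lipschitz function that is differentiable and
satisfies \eqref{DI} almost everywhere is a mild solution.
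\end{theorem}

\begin{lemma}
\label{martingale}
Let $(M_k)_{k\ge0}$ be a martingale with values in the unit ball of a Hilbert space. Then
$Q:=\sum_{k\ge1}|M_k-M_{k-1}|^2$ satisfies $\E Q\le1$ and $\E Q^2\le10$.
\end{lemma}

\begin{proof}
Set $q_k:=|M_k-M_{k-1}|^2\le4$. By orthogonality of the increments, the conditional expectation of
$\sum_{l>k}q_l$ at time $k$ is at most one. In particular, $\E Q\le1$. Since
$Q^2\le2\sum_kq_k(q_k+\sum_{l>k}q_l)$, it follows that $\E Q^2\le2(4+1)\E Q\le10$.
\end{proof}

\end{document}
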